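# The growth constant for surface subgroups of a closed hyperbolic 3-manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the counting conjecture of Kahn and Marković. For every closed orientable hyperbolic 3-manifold $M$ there is a constant $c(M)>0$ such that $\pi_1M$ has $((c(M)+o(1))g)^{2g}$ surface subgroups of genus at most $g$. The constant is the same for conjugacy classes and for commensurability classes.

## 1. Introduction

Let $M=\Gamma\backslash\mathbb H^3$ be a closed orientable hyperbolic 3-manifold. A *surface subgroup* of $\Gamma$ is a subgroup isomorphic to the fundamental group of a closed orientable surface of genus at least 2. Among those of genus at most $g$, let

- $s_2(M,g)$ count conjugacy classes;
- $s_1(M,g)$ count classes under conjugacy and commensurability;
- $s(M,g)$ count conjugacy classes of maximal surface subgroups;
- $s_0(M,g)$ count conjugacy classes of maximal quasi-Fuchsian surface subgroups.

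A quasi-Fuchsian surface subgroup lies in a unique maximal surface subgroup, the group preserving each side of its limit set. Hence $s_1$ and $s$ lie between $s_0$ and $s_2$.

Thurston [Th] proved that $s_2(M,g)$ is finite. Masters [Ma] proved $s_2(M,g)\le g^{Cg}$, and a lower bound $s_1(M,g)\ge g^{cg}$ when $M$ contains a self-transverse totally geodesic surface. The best previous result is due to Kahn and Marković [KM2]: for every $M$ and all large $g$,
$$(c_1g)^{2g}\le s_1(M,g)\le s_2(M,g)\le (c_2g)^{2g}.\tag{1.1}$$
Calegari–Marques–Neves [CMN] and Kahn–Marković–Smilga [KMS] refined such bounds for nearly Fuchsian surfaces. Han–Rao–Wan [HRW] extended (1.1) to quasi-Fuchsian surfaces in cusped manifolds.

Kahn and Marković conjectured that the two constants in (1.1) can be made to agree asymptotically [KM2, Conjecture 1.1]. The conjecture is restated in [HRW]. We prove it.

**Theorem.** *There is a constant $c(M)\in(0,\infty)$ such that*
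$$\lim_{g\to\infty}\frac1g\,s_i(M,g)^{1/2g}=c(M)\qquad(i=0,1,2).$$
*Consequently the same limit holds for Masters' function $s(M,g)$.*

### Outline

Call $n=2g-2$ the *complexity* of a surface subgroup, and let $a_n$ count conjugacy classes of complexity $n$. By (1.1),
$$\lambda=\limsup_{n\to\infty}\frac1n\log\frac{a_n}{n^n}$$
is finite. We show that $c(M)=2e^\lambda$. Starting from one large $n$ that nearly attains $\lambda$, we build almost as many surfaces at all larger scales.

1. Most of a typical surface can be placed conformally and injectively on the sphere at infinity. This holds even for virtual fibres, whose limit set is the whole sphere (§5).
2. After a sparse cut, that injectivity can be checked locally (§§4, 6).
3. Many copies of the resulting pieces can be reglued in factorially many distinct ways (§7).
4. The reglued surfaces can be closed up by small caps, again in factorially many ways (§8).

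We can afford to lose factors $e^{\delta n}$, but not $n^{\delta n}$. Every count must therefore have exactly the exponent given by the Euler characteristic.

Several ideas have precedents. The encoding in §3 follows [KM2]. Cutting along a sparse graph and completing again is inspired by Lazarovich–Levit–Minsky [LLM]. The gluing count in §7 is the calculation behind Bowen's $f$-invariant [Bow], and the arc surgery there is in the style of Hatcher [Ha]. The ladders in §8 resemble the hamster wheels of Kahn–Wright [KW].

## 2. Conventions and quoted results

The letter $C$ denotes positive constants depending only on $M$ and on choices made once and for all. Subscripts show further dependence. We use the ball model of $\mathbb H^3$, with centre $0$ and boundary $S^2$, and put $|g|=d(0,g(0))$. Homology has rational coefficients. The genus of a disconnected surface is the sum of the genera of its components.

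Given a surface subgroup $H$, let $S$ be a closed oriented surface with $\pi_1S=H$, and let $M_H=H\backslash\mathbb H^3$. For a possibly disconnected surface $A$, the symbol $\tilde A$ denotes the universal cover of one component.

We use the following known results.

**(F1)** Any two disjoint round circles in $S^2$ are separated by the limit set of a quasi-Fuchsian surface subgroup of $\Gamma$ [KM1], [KW].

**(F2)** Products of finitely many quasiconvex subgroups of $\Gamma$ are closed in the profinite topology ([Ag] and [Mi, Theorem 1.1]). Finitely generated subgroups of surface groups are separable [Sc].

**(F3)** A surface subgroup of $\Gamma$ whose limit set is not $S^2$ is quasi-Fuchsian [Bon], [Ca]. The boundary of its convex core consists of pleated surfaces, so it is covered by $Cn$ unit balls. Any $\pi_1$-injective map to $M$ from a compact surface of negative Euler characteristic is homotopic to a pleated map. This map is 1-Lipschitz for a hyperbolic metric, and can be chosen to realize the boundary and any given multicurve as geodesics [Th].

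**(F4)** The homotopy equivalence $S\to M_H$ is homotopic to a least area minimal embedding [SY], [FHS, §2]. The induced curvature is at most $-1$. By the Ahlfors–Schwarz lemma, the embedding is 1-Lipschitz for the conformal hyperbolic metric.

**(F5)** In $\mathbb H^3$, a path that is a $K$-quasigeodesic on all subpaths up to a sufficiently large length, depending on $K$, is a $C_K$-quasigeodesic [CDP, Chapter 3].

**(F6)** Every even permutation of $D$ letters can be written as $[x_1,y_1][x_2,y_2]$ in at least $(D!)^3/C$ ways. A surface group of complexity $j$ has at most $D\,2^D(D!)^j$ subgroups of index $D$. These follow from the Frobenius character formula, the estimate $\sum_\chi\chi(1)^{-2}\to2$ [MP], and Ore's theorem that even permutations are commutators.

**(F7)** Let $E$ be a compact subsurface of a closed hyperbolic surface. Form its *straightening* $E^*$ by filling in discs, discarding disc and annulus components, and making the boundary geodesic. Then $\operatorname{area}E\le\operatorname{area}E^*+\operatorname{length}\partial E$; see [KMS, §2]. If $E$ has $b$ essential boundary circles, it follows that
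$$\operatorname{area}E\le4\pi\operatorname{genus}E+2\pi b+\operatorname{length}\partial E.\tag{2.1}$$

When we apply the coarea formula to a Lipschitz function, we tacitly smooth the function and choose a generic level.

A *labelled surface* is a compact oriented surface $P$ with a finite set $V$ of vertices meeting every component, and a homomorphism $\theta$ from the fundamental groupoid $\pi_1(P,V)$ to $\Gamma$. It assigns elements $g_x\in\Gamma$ to the vertices of $\tilde P$, uniquely up to left translation, by the rule $g_x^{-1}g_y=\theta(x,y)$. Isomorphisms are taken up to isotopy fixing $V$. The *weight* of a family of objects is $\sum1/|\mathrm{Aut}|$, summed over isomorphism classes.

## 3. Two upper bounds

Let $Z$ be a connected surface of genus $h$ mapped to $M$. A *code* for $Z$ is a one-faced ribbon graph of genus $h$, with the boundary circles of $Z$ attached at corners and subdivided into edges. Every edge carries a label $\theta\in\Gamma$ with $|\theta|\le C$. The code cuts $Z$ into a disc, so it determines the map up to homotopy.

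The ribbon graph is a plane tree with $2h$ extra edges, whose ends can be paired in $(4h-1)!!$ ways. All other data involve exponentially many choices. So the number of codes of genus $h$ with at most $t$ edges is at most
$$C^th^{2h}.\tag{3.1}$$
A $\pi_1$-injective pleated surface has a code with at most $C(\operatorname{area}Z+\operatorname{length}\partial Z)$ edges. To get one, take the Voronoi decomposition of a net at a scale below the injectivity radius of $M$, and delete the edges crossing a spanning tree of the dual graph.

Call $H$, of complexity $n$, *typical* if every multicurve on $S$ whose geodesic representatives in $M$ have total length at most $n$ has at most $n/\sqrt{\log n}$ components. Components of a multicurve are essential and pairwise non-isotopic. In particular, for fixed $L$, a multicurve all of whose components have length at most $L$ in $M$ has $o(n)$ components. All $o(n)$ estimates below are uniform over typical $H$.

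**Lemma 3.1.** *At most $n^n\exp(Cn-\frac13n\sqrt{\log n})$ conjugacy classes of complexity $n$ are not typical.*

*Proof.* Pleat along a multicurve with $j$ components and total length at most $n$, and cut along it. Suppose there are $r$ pieces, of which $r_+$ have positive genus and $r_0$ are planar. Then $r_0\le2j/3$. With $j'=j-r+1$, the genera $h_i$ of the pieces sum to $g-j'$.

The pieces have codes with $Cn$ edges in total. For $h\ge1$, the bound (3.1) is at most $C^tn^{2h-2}$. List the pieces along a spanning tree of their adjacency graph. The gluings along that tree cost $C^n$ choices, and the other gluings cost at most $(2j')^{j'}$. The total is at most $C^nn^{u}$, where
$$u=2\sum h_i-2r_++j'=2g-j+r-1-2r_+\le n+2-j/3.$$
Now sum over $j>n/\sqrt{\log n}$. ∎

Let $A$ be a labelled surface whose vertices lie on $\partial A$ and meet every boundary circle. Assume that boundary edges have labels with $|\theta|\le C$. A *completion* of $A$ is a closed labelled surface $S=A\cup Z$ with the same vertices, such that $\theta$ is injective on $\pi_1S$, the curves $\partial A$ are essential, and $Z$ is connected.

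**Lemma 3.2.** *Up to isomorphisms that are the identity on $A$, there are at most $n^{k+2}C^{k+|V|}$ completions of complexity $n$, where $k=n+\chi(A)$.*

*Proof.* Let $Z$ have genus $h$ and $b$ boundary circles, so that $2h+b=k+2$. Pleat $Z$, or collapse it to a geodesic if it is an annulus. A vertex on a boundary circle with $\ell$ edges lies within distance $C\ell$ of the corresponding geodesic. Hence $Z$ has a code with the given boundary circles and at most $C(k+|V|)$ edges. Multiply (3.1) by the at most $b!\,C^{|V|}$ ways to attach the circles to $A$. ∎

## 4. Pruning

An *$\epsilon$-model* for $H$ consists of the following data.

- An essential subsurface $A_0\subset S$, possibly all of $S$, with a hyperbolic metric with geodesic boundary.
- A region $F\subset A_0$ triangulated by geodesic triangles with sides in $[1/C,1/10]$ and angles at least $1/C$. It has area at least $(2\pi-\epsilon)n$ and at most $\epsilon n$ boundary edges.
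- $H$-equivariant labels $g_x\in\Gamma$ on the vertices of the preimage of $F$ in $\tilde S$, with $|g_x^{-1}g_y|\le C$ for adjacent $x,y$.

The model has *multiplicity at most $\mu$* if $x\mapsto g_x$ is at most $\mu$-to-one on each component of that preimage. A *cut-down* of $F$ is obtained by deleting triangles and cutting along edges. We regard it as a subsurface of $S$ by shrinking it slightly.

**Lemma 4.1.** *For every small $\eta>0$ there is $\epsilon>0$, and then for every $\mu$ there is $K$, with the following property. If $H$ is typical and $n$ is large, every $\epsilon$-model of multiplicity at most $\mu$ has a cut-down $A$ such that:*

1. *$A$ has $o(n)$ components. Each is $\pi_1$-injective, has positive genus, and has one boundary circle.*
2. *$A$ has area at least $(2\pi-\eta)n$ and at most $\eta n$ boundary edges. Hence $-\chi(A)\ge(1-\eta)n$.*
3. *Every vertex is within $K$ edges of $\partial A$. The 1-skeleton of $\tilde A$ is $K$-quasi-isometric to a tree, and $x\mapsto g_x(0)$ is a $K$-quasi-isometric embedding of it.*
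4. *The length of the shortest essential edge loop in $A$ tends to infinity with $n$.*

*Proof.* We first observe that, for fixed $L$, only $o(n)$ vertices lie within distance $L$ of an edge loop of length at most $L$ that is essential in $S$. Take a maximal disjoint family of simple such loops. At most $C_L$ of them lie in one isotopy class, because in an annular cover of $A_0$ the points on essential loops of length at most $L$ have area at most $C_L$. Typicality now shows that the family has $o(n)$ members.

Fix a large $L$. Among the vertices at distance at least $L$ from $\partial F$, choose a maximal $L$-separated set. All but $o(n)$ of its points are centres of embedded discs of radius $L/2$, so it has at most $Ce^{-L/2}n+o(n)$ points. Delete a triangle at each. Every vertex is now within $CL$ edges of the boundary.

Choose a forest of shortest paths joining all vertices to the boundary. Let $\mathcal G$ have a vertex in each triangle and an edge across each interior edge not in the forest. Then $\mathcal G$ is a spine. The trees of the forest have at most $C_L$ edges, so the universal covers of the spine and the surface are $C_L$-quasi-isometric.

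Deleting an edge of $\mathcal G$ corresponds to cutting along the dual edge and along the forest paths from its endpoints. This preserves the properties just listed and creates at most $CL$ boundary edges. We delete edges in four rounds.

*Round 1.* While some component has more than one boundary circle, delete an edge with different circles on its two sides. This merges the circles. Afterwards each component is $\pi_1$-injective unless it is the complement of a disc in $S$. In that case delete one more nonseparating edge. Universal covers of components now embed in $\tilde S$. Give each triangle the label of one of its vertices; these labels have multiplicity at most $C\mu$.

*Round 2.* Delete an edge from each cycle of length at most $L^*$. By the opening observation this takes $o(n)$ deletions, provided $L^*$ tends to infinity slowly enough with $n$.

*Round 3.* Put $p=e^{-L}$. For a reduced path with a lift from $x$ to $y$, let $j=\lfloor|g_x^{-1}g_y|\rfloor$. Call the path *bad* if its length $\ell$ satisfies $3(j+b)/p<\ell\le L^*$. Here $b$ is a constant to be chosen. At most $C\mu e^{2j}$ reduced paths with a given $j$ start at a given vertex. A bad path has distinct edges, by Round 2.

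Delete each edge independently with probability $p$, and then delete one edge from each surviving bad path. The expected number of deletions is at most
$$Cpn+C\mu n\sum_{j\ge0}e^{2j-3(j+b)}\le 2Cpn$$
if $b=b(\mu,L)$ is large. Fix an outcome achieving this bound. By (F5), all remaining reduced paths are uniform quasigeodesics in $\mathbb H^3$.

*Round 4.* Merge boundary circles again as in Round 1, and discard discs.

Each deletion changes the number of boundary circles by one. So the total number of deletions is at most $C(\epsilon+e^{-L/2})n+o(n)$. Discarded discs have area at most their perimeter. Taking $L$ large and $\epsilon=e^{-L}$ gives (2), using (F7). Statements (3) and (4) hold by construction. Finally, $\partial A$ has length at most $n$ in $M$, and no three of its circles are isotopic. Typicality gives the count in (1). ∎

## 5. Placing most of a surface at infinity

**Proposition 5.1.** *Let $\epsilon>0$, let $H$ be typical, and let $n$ be large. There is an essential subsurface $A_0\subset S$, with a hyperbolic metric with geodesic boundary, such that*
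$$\operatorname{area}A_0\ge(2\pi-\epsilon)n,\qquad\operatorname{length}\partial A_0\le\epsilon n.$$
*Moreover there is an $H$-equivariant map $\phi$ from the preimage of $\operatorname{int}A_0$ in $\tilde S$ to $S^2$ that is conformal and injective on each component.*

We do not require $\phi$ to preserve orientation. For quasi-Fuchsian $H$ one can take a component of the conformal boundary. The content of the proposition is the case of virtual fibres.

Realize $S\subset M_H$ as in (F4), so that $\tilde S\subset\mathbb H^3$. Write $d_S$ for the intrinsic hyperbolic distance and $d\le d_S$ for the ambient distance. The injectivity radius of $S$ is at least that of $M$, so we can triangulate $S$ as in §4. Label the vertices equivariantly so that $d(x,g_x(0))\le\operatorname{diam}M$.

We use the following fact twice. If $W\subset M_H$ is covered by $w$ unit balls, its $D$-neighbourhood $\mathcal N_D(W)$ satisfies
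$$\operatorname{rank}\big(H_1(\mathcal N_D(W))\to H_1(M_H)\big)\le C_Dw.\tag{5.1}$$
Indeed, the neighbourhood lies in $C_Dw$ simplices of the lift of a fixed triangulation of $M$.

**Lemma 5.2.** *Given $D$ and $\eta$, there is $\mu$ such that, for all but $\eta n$ vertices of $S$, at most $\mu$ vertices of $\tilde S$ lie within ambient distance $D$ of a lift.*

*Proof.* Let $W$ be the set of exceptional vertices for a given $\mu$. A packing argument covers $W$ by $C_Dn/\mu$ unit balls of $M_H$. Fix a large $T$. By the coarea formula, for some $t\in[1,T]$ the subsurface $E=S\cap\mathcal N_t(W)$ has boundary length at most $Cn/T$.

The image of $H_1(E)$ in $H_1(S)=H_1(M_H)$ has rank at least $2\operatorname{genus}E$. By (2.1) and (5.1),
$$|W|\le C\operatorname{area}E\le Cn/T+C_{T,D}\,n/\mu.$$
Choose $T$, and then $\mu$. ∎

*Proof of Proposition 5.1.* For a $\pi_1$-injective cut-down $Y$ of $S$, regard $\tilde Y$ as a subset of $\tilde S$. Let $X_0(\tilde Y)$ be the closed convex hull of its vertices. Let $\tilde Y'$ be the component of $\tilde S\cap\mathcal N_2(X_0(\tilde Y))$ containing $\tilde Y$.

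**Step 1.** *Given $\eta$ and $D$, there is $L(\eta,D)$ such that, for large $n$, there is a $\pi_1$-injective cut-down $Y$ with these properties. It has no disc or annulus components, at most $\eta n$ boundary edges, and $-\chi(Y)\ge(1-\eta)n$. Each $\tilde Y$ is quasiconvex in $\mathbb H^3$, and*
$$z,z'\in\tilde Y',\quad d(z,z')\le D\quad\Longrightarrow\quad d_S(z,z')\le L(\eta,D).\tag{5.2}$$

By Lemma 5.2, deleting a small proportion of the triangles gives a model of bounded multiplicity. Apply Lemma 4.1 with $\eta/4$ to get $Y_0$ and $K$. Since $\tilde Y_0$ is a quasi-isometrically embedded quasi-tree, all its connected subcomplexes are uniformly quasiconvex. So there is $K'$ such that the 2-neighbourhood of the hull of any such subcomplex lies within $K'$ of its vertices.

The *depth* of a point of $\tilde S$ is its $d_S$-distance from $\tilde Y_0$. For a vertex $y$ of $\tilde Y_0$, let $J(y)$ be the set of positive integers occurring as depths of points within ambient distance $K'$ of $y$. Given $\eta'>0$, Lemma 5.2 bounds $|J(y)|$ for all but $\eta'n$ vertices of $Y_0$. By averaging, there are a bound $L'$ independent of $n$ and an integer $1\le j\le L'$ such that $j\in J(y)$ for at most $2\eta'n$ vertices.

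Delete the triangles containing those vertices. Cut along shortest paths from the resulting holes to $\partial Y_0$, and discard discs and annuli. Call the result $Y$. It is $\pi_1$-injective because every hole is joined to $\partial Y_0$. We have created at most $CK\eta'n$ boundary edges, so the numerical requirements hold for small $\eta'$.

By construction, $\mathcal N_2(X_0(\tilde Y))$ contains no point of depth $j$. Hence the connected set $\tilde Y'$ has depth less than $L'$ everywhere. Now (5.2) follows from the quasi-isometric embedding of $\tilde Y_0$.

**Step 2.** *We can choose $Y$ as in Step 1 together with a set $W$ of at most $3\eta n$ vertices of $S$ so that the following holds.*

> (∗) If $z,z'\in\tilde Y'$ lie in different components of $\tilde S\setminus\tilde Y$ and $d(z,z')\le D$, then $z$ projects to within distance 1 of $W$.

Put $L_0=1$. Given $L_i$, choose $\eta_i\le\eta$ so small that the $(L_i+3)$-neighbourhood in $S$ of any $\eta_in$ edges contains at most $\eta n$ vertices. Put $L_{i+1}=L_i+L(\eta_i,D)+2$.

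Call a vertex *$i$-bad* if it has a lift $x$ for which some vertex $x'\in\tilde S$ satisfies
$$d(x,x')\le D+2,\qquad L_i<d_S(x,x')\le L_{i+1}.$$
By Lemma 5.2, all but $\eta n$ vertices are $i$-bad for at most $\mu$ values of $i$. So for some $i\le C\mu/\eta$, at most $2\eta n$ vertices are $i$-bad.

Take $Y$ from Step 1 with parameter $\eta_i$. Let $W$ consist of the $i$-bad vertices and the vertices within $L_i+3$ of $\partial Y$. Given $z,z'$ as in (∗), choose vertices $x,x'$ within distance 1 of them. If $d_S(x,x')>L_i$, then $x$ is $i$-bad by (5.2). Otherwise $x$ is within $L_i+3$ of $\partial\tilde Y$, since the geodesic from $z$ to $z'$ meets $\tilde Y$. This proves (∗).

**Step 3: the convex hull.** For a component of $Y$ with group $G$, put
$$X=G\backslash\mathcal N_r(X_0(\tilde Y)),\qquad\Sigma=\partial X.$$
Here $r\in(1,2)$ is chosen so that $\Sigma$ is transverse to $G\backslash\tilde S$. This is possible by Sard's theorem for $C^{1,1}$ functions on surfaces [Ba]. The manifold $X$ is compact and $\chi(\Sigma)=2\chi(G)$. We use the same letters for the disjoint unions over all components of $Y$.

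Let $Y''$ be the component of $X\cap(G\backslash\tilde S)$ containing $Y$, and let $\gamma=\partial Y''\subset\Sigma$. Distance to a convex set is subharmonic on a minimal surface. So the complement of $Y''$ in $G\backslash\tilde S$ has no relatively compact component, and $Y''$ is $Y$ with collars attached. In particular, different lifts of $\gamma$ lie in $\tilde Y'$ and in different components of $\tilde S\setminus\tilde Y$.

The properly embedded surface $Y''$ carries $\pi_1X$ isomorphically. It therefore separates $X$, and both sides are products [He, Theorem 10.2]. Thus $\gamma$ cuts $\Sigma$ into two copies $Y^+$ and $Y^-$ of $Y$.

We claim that
$$\operatorname{area}\Sigma\le Cn,\tag{5.3}$$
with $C$ independent of $D$ and $\eta$.

The surface $\Sigma$ is $C^{1,1}$, with principal curvatures $k_1,k_2\in[\tanh r,\coth r]$ almost everywhere. The part projecting to vertices of $Y$ has area at most $Cn$. Elsewhere the nearest point of $X_0$ is interior to a segment of $X_0$, so one principal curvature equals $\tanh r$. There the Jacobian of the projection to $\partial X_0$ is
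$$\prod_i(\cosh r-k_i\sinh r)=1-k_1k_2,$$
which is minus the Gauss curvature. Gauss–Bonnet gives $\operatorname{area}(G\backslash\partial X_0)\le Cn$ in total.

Now let $p\in\partial X_0$ be farther than a large constant from $\tilde Y$. Since $p$ lies in the hull and $\tilde Y$ is connected, three vertices of $\tilde Y$ subtend pairwise angles of at least $1/2$ at $p$. The triangle they span contains a flat disc of definite radius within bounded distance of $p$. Cone this disc to a suitable point beyond a support plane at $p$. Every segment of the cone crosses $\partial X_0$, so $\partial X_0$ has area at least $1/C$ within distance $C$ of $p$.

It follows that $G\backslash\partial X_0$, and hence $\Sigma$, is covered by $Cn$ unit balls. A convex surface has bounded area in a unit ball, which proves (5.3).

The outward normal flow identifies $\Sigma$ with the conformal boundary $G\backslash\Omega(G)$. This identification is $C$-Lipschitz for the Poincaré metric on the target, by the Schwarz lemma applied to the discs beyond tangent planes. Also, essential loops on $\Sigma$ have length at least $1/C$, because its lift to $\mathbb H^3$ has tangent unit balls on both sides. Write $\operatorname{area}_P$ for Poincaré area, and continue to measure length in $\Sigma$. Then (2.1) gives
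$$\operatorname{area}_PE\le C(\operatorname{genus}E+\operatorname{length}\partial E)\qquad(E\subset\Sigma).\tag{5.4}$$
The kernel of $H_1(\Sigma)\to H_1(X)$ is isotropic for the intersection form, so
$$\operatorname{genus}E\le\operatorname{rank}\big(H_1(E)\to H_1(X)\big).\tag{5.5}$$

**Step 4: a neighbourhood of $\gamma$ is small.** Let $D$ be large. By (5.3) and the coarea formula, there are $t_1\in[D/4,D/2]$ and $t_2\in[D,2D]$ such that the following subsurfaces have boundary length at most $Cn/D$:

- $E_1$, the intrinsic $t_1$-neighbourhood of $\gamma$ in $\Sigma$;
- $E_2$, the preimage in $\Sigma$ of $\mathcal N_{t_2}(W)\subset M_H$.

The kernel of $H_1(X)=H_1(Y)\to H_1(M_H)$ lies in the span of the boundary circles of $Y$, so it has rank at most $\eta n$. By (5.1) and (5.5), $\operatorname{genus}E_2\le C_D\eta n$.

By (∗), a lift of a point of $E_1\setminus E_2$ is within $t_1$ of exactly one lift of $\gamma$. This lift is locally constant. Hence every loop in $E_1\setminus E_2$ is conjugate in $G$ to a power of a boundary circle of $Y$. By (5.5), $\operatorname{genus}(E_1\setminus E_2)\le\eta n$. Therefore (5.4) gives
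$$\operatorname{area}_P(E_1\cup E_2)\le Cn/D+C_D\eta n.$$

The total Poincaré area of $\Sigma$ is at least $4\pi(1-\eta)n$. The complement of $E_1\cup E_2$ misses $\gamma$, and at least half of its area lies in one of $Y^\pm$. Let $A_0$ be the straightening of that part. Choose $D$ large and then $\eta$ small. By (F7), $A_0$ has the required area and boundary length.

Finally, $A_0$ is isotopic to an essential subsurface of $Y^\pm\cong Y$, so the group of each component injects into $G$. Hence the universal cover of its interior embeds in $\Omega(G)$. This embedding is $\phi$. ∎

## 6. Patterns

A *bead* is a closed round disc in $S^2$ with two disjoint closed arcs in its boundary, its *entrance* and its *exit*. A *string* from a bead to a disjoint bead is a closed topological rectangle meeting them exactly in two opposite sides. These sides are the exit of the first bead and the entrance of the second.

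An *alphabet* consists of finitely many beads $D_a$ and finitely many *letters* $e=(a,a',s,R)$. Here $s\in\Gamma$, and $R$ is a string from $D_a$ to $sD_{a'}$.

Consider a labelled surface $P$ whose vertices lie on $\partial P$ and meet every boundary circle. Let $\sigma$ send each vertex to the next one along the oriented boundary. Suppose each vertex $x$ carries a letter of the form
$$e(x)=\big(a(x),\,a(\sigma x),\,\theta(x,\sigma x),\,R(x)\big).$$
Each vertex of $\tilde P$ then has a bead $g_xD_{a(x)}$ and a string $g_xR(x)$. Write $E_x$ for their union.

We call $P$ a *pattern* if, in each $\tilde P$, the beads are pairwise disjoint, the strings are pairwise disjoint, and each string meets only the two beads it joins. In particular, $\theta$ is injective on the group of each component.

A pattern is *$K$-controlled* if it satisfies the following two conditions. The constant $c_0>0$ will depend only on $M$.

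- **(C1)** There is an embedded graph $\tau\supset\partial P$, with vertex set $V$ and valence at most $K$, that cuts $P$ into discs. The map $x\mapsto g_x(0)$ is a $K$-quasi-isometric embedding of its lift $\tilde\tau\subset\tilde P$.
- **(C2)** For all vertices $x,y$ of $\tilde P$, the Euclidean distance from $g_x^{-1}g_y(0)$ to $g_x^{-1}E_x$ is at least $c_0$.

**Proposition 6.1.** *There are an alphabet and a constant $c_0$ with the following property. For every small $\delta>0$ there is $K$ such that, for infinitely many $n$, there are $m\in[(1-\delta)n,n]$ and a family of $K$-controlled patterns with $\chi=-m$ of weight at least*
$$n^me^{(\lambda-C\delta)n}.$$
*Each member has at most $\delta n$ vertices and $o(n)$ boundary circles. The length of its shortest essential $\tau$-loop tends to infinity with $n$.*

The alphabet does not depend on $\delta$. This is what will make the caps in §8 cheap.

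*Proof.* Let $H$ be typical, and apply Proposition 5.1 with $\epsilon$ small in terms of $\delta$. Let $z\in\tilde A_0$ be at distance at least 3 from the boundary. By Koebe's distortion theorem and the cocompactness of $\Gamma$, there is $g_z\in\Gamma$ such that $g_z^{-1}\phi|_{B(z,3)}$ lies in a fixed compact family of univalent maps. This has three consequences.

- The injectivity radius at $z$ is at least $1/C$. Otherwise a deck transformation would be conjugate to a nontrivial element of $\Gamma$ close to the identity.
- If $z,z'$ are two such points at distance at most 2, then $|g_z^{-1}g_{z'}|\le C$.
- Only boundedly many points of a $1/C$-separated set in $\tilde A_0$ can share a label. Indeed, disjoint small balls about them have disjoint images of definite spherical area.

Take a Delaunay triangulation of a net in this region, and choose the labels of its vertices equivariantly. The triangles meeting the set at distance at least 4 from $\partial A_0$ form a $C\epsilon$-model of multiplicity at most $C$. Lemma 4.1, with $\eta=\delta$, gives a cut-down $A$. Let $V$ be its set of boundary vertices. Collapsing a forest of shortest paths to the boundary gives (C1).

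Push $\partial A$ a fixed small distance into $A$ and smooth it. This gives curves of bounded curvature with disjoint embedded collars of definite width. Mark a point near each $x\in V$, keeping the marked points a definite distance apart. Near $x$, the images of these curves under $g_x^{-1}\phi$ have the same kind of uniform bounds in the round sphere.

Place a bead of small fixed radius at each marked point, with entrance and exit where the curve crosses it. Join consecutive beads by thin strings following the curve. Uniformly small perturbations preserve the disjointness conditions. So, by compactness, we can take first the beads and then the strings from finite lists depending only on $M$. Make the choices equivariantly. Then $A$ is a pattern, and $E_x\subset\phi(B(x,1/2))$.

To check (C2), suppose that $g_x^{-1}g_y(0)$ is very close to $g_x^{-1}E_x$. Then $y$ is at distance greater than 2 from $x$, and $S^2\setminus\phi(B(x,1))$ has very small visual diameter from $g_y(0)$. But this set contains $\phi(B(y,1))$, a contradiction.

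It remains to count. Take $n$ with $a_n\ge n^ne^{(\lambda-\delta)n}$. By Lemma 3.1, at least $a_n/(4n)$ typical classes give the same value $m=-\chi(A)$. In each case $S$ is a completion of $A$, since each component of $A$ has one boundary circle.

The group $\mathrm{Aut}(A)$ acts on the completions of $A$ without changing the conjugacy class of $H$. Suppose an automorphism fixes a completion and a vertex. Its extension to $S$ acts trivially on $\pi_1S$, because $\theta$ is injective. Its lift therefore preserves each component over $A$ and each bead, so the automorphism is trivial. Thus stabilizers have order at most $|V|\le n$.

By Lemma 3.2, a given $A$ arises from at most $n^{n-m+3}C^{\delta n}/|\mathrm{Aut}(A)|$ classes. The weight bound follows. ∎

Fix this alphabet, discarding letters that occur in no pattern.

## 7. Regluing

**Proposition 7.1.** *For every small $\delta>0$ there are integers $n$ and $m\in[(1-\delta)n,n]$, and integers $v_e\ge0$ with $\sum v_e\le\delta n$, such that the following holds for every $d\ge1$. There is a family of patterns with $\chi=-dm$, and with exactly $dv_e$ vertices of each letter $e$, whose weight is at least*
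$$(dn)^{dm}e^{(\lambda-C\delta)dn}.$$

*Proof.* Start with the family of Proposition 6.1. In this proof, "bounded" means bounded in terms of $K$ and $\delta$, independently of $n$. We take $n$ large at the end.

We will cut the patterns into tiles and reglue the tiles. Different gluings must give different patterns, so we first make the tiling canonical by adding a small amount of data.

**Markings.** A *chord* is a pair of distinct vertices $x,y$ of $\tilde P$. It is *short* if $|g_x^{-1}g_y|\le2K$. Nontrivial edges of $\tilde\tau$ are short chords. Two chords *cross* if their endpoints are linked. Paths in $\tilde\tau$ joining linked pairs must meet, so the endpoints of two crossing short chords lie within a bounded distance $R_1$ of each other.

On each boundary circle, mark some vertices with gaps of at most $\ell_0$. This takes at most $|V|/\ell_0+o(n)$ marks. Give each mark one of $q$ colours. Define the colour of an arbitrary vertex to be the colour of the last mark at or before it, together with the number of steps since that mark.

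With $q=C_K\ell_0$, greedy colouring gives different colours to any two distinct vertices of $\tilde P$ within distance $R_1$. Here we use that $P$ has no short essential loops. Choose $\ell_0$ so large that, for large $n$,
$$q^{\#\text{marks}}\le e^{\delta n}.\tag{7.1}$$
Fix one such marking of each pattern. Colour a short chord by the colours of its endpoints. Short chords of the same colour do not cross.

**The canonical tiling.** Begin with the boundary edges, and process the colours of short chords in a fixed order. At each stage we have a non-crossing family of chords. It cuts each short chord of the current colour into pieces, each lying in one complementary region. Whenever an endpoint of a piece lies inside a side of its region, slide it to a vertex in the direction of the boundary orientation of that region. Add the resulting chords, omitting trivial and repeated ones.

The pieces are disjoint and all slide in the same direction, so the family remains non-crossing. There are boundedly many stages. By induction, all chords produced have bounded length in $\tilde\tau$, and each stage is a local rule of bounded range.

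Let $\tilde\tau^*$ be the final family. It is invariant under deck transformations and has bounded valence. The endpoints of each short chord are joined by a bounded path in it. So $\tilde\tau^*$ is connected, it is uniformly quasi-isometric to $\tilde\tau$, and it cuts $\tilde P$ into polygons, which we call *tiles*.

The boundary of a tile is an isometrically embedded cycle in $\tilde\tau^*$. Its two halves are uniform quasigeodesics in $\mathbb H^3$ with the same endpoints. Hence tiles have boundedly many sides.

**Gluing by types.** The tiles of $\tilde P$ are arranged in a tree. Fix a large $R$. The *type* of an oriented interior side records the tiles to depth $R$ on both sides of it, with their labels, letters and markings. The *type* of a tile records the tile and the tiles to depth $R$ behind each of its sides. There are boundedly many types.

No tile type has a nontrivial rotation, and no side type equals its reverse. Such a symmetry would have holonomy of finite order, hence trivial holonomy, and two beads would coincide.

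At the cost of a factor polynomial in $n$, assume that all our marked patterns have the same number $n_t$ of tiles of each type $t$. This fixes the letter counts $v_e$. It also fixes the number $m_s$ of interior sides of each unoriented type $s$, and $m=\sum m_s-\sum n_t$.

Take $dn_t$ tiles of each type $t$, and glue sides of matching types in all possible ways. These gluings have weight
$$w_d=\prod_s(dm_s)!\Big/\prod_t(dn_t)!.$$
Our marked patterns occur among the gluings for $d=1$, so $w_1\ge n^me^{(\lambda-C\delta)n}$. Stirling's formula gives
$$\log w_d\ge d\log w_1+dm\log d-C_{K,\delta}\,d\log n.$$
For large $n$, and all $d$, we obtain
$$w_d\ge(dn)^{dm}e^{(\lambda-C\delta)dn}.\tag{7.2}$$

**Each gluing is a pattern.** By induction on depth, the depth-$R$ neighbourhood of each tile in the universal cover of a gluing is the one its type prescribes. For large $R$, (F5) shows that $x\mapsto g_x(0)$ is a quasi-isometric embedding, with constants independent of $R$.

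Choose $R'$ large, and then $R$ much larger. The disjointness conditions for vertices within distance $R'$ are inherited from the original patterns. Suppose $x$ and $y$ are farther apart. Let $y'$ be the vertex at distance $R'$ from $x$ on a geodesic to $y$. By the Morse lemma, $g_x^{-1}g_y(0)$ and $g_x^{-1}g_{y'}(0)$ are within Euclidean distance $c_0/2$. So (C2) holds with constant $c_0/2$ for $(x,y)$, and likewise for $(y,x)$.

Put $f=g_x^{-1}g_y$. The set $g_y^{-1}E_y$ stays at distance at least $c_0/2$ from $f^{-1}(0)$. Hence $f$ maps it to within $Ce^{-|f|}$ of $f(0)$. Its image therefore misses $g_x^{-1}E_x$, and $E_x\cap E_y=\emptyset$.

**Different gluings are different.** In a gluing, short chords have bounded combinatorial length, and the tiling rule has bounded range. For large $R$, the rule therefore returns exactly the tiles that were glued. So the marked pattern determines the gluing.

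A gluing has $d$ times as many marks as an original pattern. By (7.1), forgetting the marking divides the weight by at most $(2e)^{\delta dn}$. The proposition follows from (7.2). ∎

## 8. Capping

Fix an element $\omega\in\Gamma\setminus\{1\}$. It will be chosen in §9, depending only on $M$.

**Proposition 8.1.** *Let $P_0$ be a pattern with $v$ vertices. There is an integer $k$ with $|k|\le Cv$ such that the following holds for every $d\ge1$. Let $\mathcal P$ be a family of patterns whose letter counts and Euler characteristic are $d$ times those of $P_0$, and put $N=d(k-\chi(P_0))$. Then there are at least*
$$\operatorname{weight}(\mathcal P)\,(dv)^{dk}\Big(2+\frac N{dv}\Big)^{-Cdv}$$
*conjugacy classes of quasi-Fuchsian surface subgroups of complexity $N$ that contain a conjugate of a nontrivial power of $\omega$.*

### 8.1. A surface inside a strip

A *strip* for $c\in\Gamma\setminus\{1\}$ is the interior of a $c$-invariant embedded copy of $[0,1]\times\mathbb R$ in $S^2$ on which $c$ acts by translation.

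**Lemma 8.2.** *Let $U$ be a strip for $c$, and let $B=S^2\setminus U$. There is a surface subgroup $F$ of genus at least 4, in which $c$ is a nonseparating simple closed curve, such that $fB\cap B=\emptyset$ for all $f\in F\setminus\langle c\rangle$.*

*Proof.* By (F1), a core line of $U$ is covered by the $\langle c\rangle$-translates of finitely many Jordan domains that meet it, have closures in $U$, and are bounded by limit sets $\Lambda(F_i)$ of quasi-Fuchsian surface subgroups. Discard any domain contained in a translate of another. The union $\Xi$ of the translates of the $\Lambda(F_i)$ is then connected.

Let $B^\circ$ be $B$ minus the fixed points of $c$. It is connected, and $\langle c\rangle\backslash B^\circ$ is a compact annulus. Cover $B^\circ$ by the translates of finitely many Jordan domains whose closures miss $\overline\Xi$, bounded by limit sets $\Lambda(W_j)$ of quasi-Fuchsian surface subgroups.

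The elements $f\in\Gamma$ with $f\Lambda(F_i)\cap\Lambda(W_j)\ne\emptyset$ form finitely many double cosets $W_jsF_i$, because the two convex hulls must come within distance 1. No such $s$ lies in $W_j\langle c\rangle F_i$. By (F2), there is a finite-index normal subgroup $\Gamma_0$ such that $\langle c\rangle\Gamma_0$ misses all these double cosets.

Let $Q$ be generated by $c$ and the groups $F_i\cap\Gamma_0$. Each generator moves $\Xi$ to a set meeting $\Xi$, so $Q\Xi$ is connected. It misses every $\Lambda(W_j)$, and hence misses the domains covering $B^\circ$. Its closure is $\Lambda(Q)$. Thus $\Lambda(Q)$ is connected, and $B^\circ$ lies in a simply connected component of $\Omega(Q)$.

The group $Q$ has no parabolics or torsion. By Ahlfors' finiteness theorem [Ah], the stabilizer of that component is a closed surface group. It contains $c$. Its elements $f$ with $fB^\circ\cap B^\circ\ne\emptyset$ form finitely many double cosets of $\langle c\rangle$. By (F2), pass to a finite-index subgroup that contains $c$ and avoids the nontrivial ones.

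Now $\langle c\rangle\backslash B^\circ$ embeds in the surface, so $c$ is simple. Distinct translates of $B^\circ$ then have distinct endpoints, which lie in the limit set. So the translates of $B$ are disjoint too. A further finite cover to which $c$ lifts makes $c$ nonseparating and the genus at least 4. ∎

### 8.2. Ladders

We next attach bands to a pattern so that its boundary circles become powers of finitely many fixed elements.

Choose disjoint closed round discs $O_\pm$ with $\omega(S^2\setminus\operatorname{int}O_-)=O_+$, and disjoint arcs $\alpha,\alpha'\subset\partial O_-$. In the annulus between the discs, choose a rectangle $R_0$ from $\alpha'$ to $\omega\alpha'$ and a closed round disc $\Delta$ disjoint from it.

For each bead $D_a$, choose $u_a\in\Gamma$ mapping $O_-\cup O_+\cup R_0\cup\Delta$ into the interior of $D_a$. In the rest of $D_a$ choose two disjoint rectangles, one from the entrance to $u_a\alpha$ and one from $u_a\omega\alpha$ to the exit. These two and $u_aR_0$ are the *seams* of the bead. For a vertex $x$, put $h_x=g_xu_{a(x)}$.

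Let $P$ be a pattern, and let $\kappa$ be a permutation of its vertices that preserves letters. Put $\rho=\sigma\kappa^{-1}$. At each vertex place an incoming foot and then an outgoing foot, in the boundary order. For each $x$, attach an orientable band from the outgoing foot at $x$ to the incoming foot at $\rho x$, with label $u_{a(x)}\omega u_{a(\rho x)}^{-1}$. The resulting *ladder* $\hat P$ has $\chi(\hat P)=\chi(P)-|V|$. Its boundary circles are of two kinds.

- A cycle of $\kappa$ with letter $e=(a,a',s,R)$ gives a circle representing a power of $c_e=su_{a'}\omega^{-1}u_a^{-1}$.
- A cycle of $\rho$ gives a circle representing a conjugate of a power of $\omega$.

In each case the exponent is the length of the cycle.

The universal cover of a component of $\hat P$ is a tree of copies of the surfaces $\tilde P$. In one copy the discs $h_xO_\pm$ are disjoint, and all strings, seams and discs $h_x\Delta$ lie outside their interiors. If a band leads from $x$ to $y$, then $h_y=h_x\omega$, so $h_xO_+$ and $h_yO_-$ are complementary discs. By induction along the tree, the strings, seams and discs $h_z\Delta$ beyond this band lie in $h_xO_+$, and those before it lie in $h_yO_-$.

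Along each boundary line $\ell$, the strings and seams join end to end and form a strip $U_\ell$. The preceding paragraph shows:

> (L) Within the universal cover of one component of a ladder, the strips $U_\ell$ and the discs $h_x\Delta$ are all pairwise disjoint.

For a line of the first kind, $U_\ell=g_xU_e$, where $U_e$ is a strip for $c_e$ depending only on $e$. For a line of the second kind, $U_\ell=h_xU_\omega$, where $U_\omega$ is a fixed strip for $\omega$.

Apply Lemma 8.2 to these finitely many strips, and cut each resulting surface along its distinguished curve. We get fixed connected surfaces $T_e$ and $T_\omega$. Each has genus at least 3 and two boundary circles, which are oppositely oriented copies of that curve. Different boundary lines in a universal cover are different lifts of the curve, so:

> (T) Within the universal cover of $T_e$ or $T_\omega$, the complements $S^2\setminus U_\ell$ of the strips of the boundary lines are pairwise disjoint.

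### 8.3. Proof of Proposition 8.1

**Balancing the boundary.** For a pattern $P$, let $[P]$ be its vector of letter counts together with $\chi(P)$ modulo 2. These vectors generate a subgroup of a finitely generated abelian group. That subgroup is generated by $[A_1],\dots,[A_r]$ for some connected patterns $A_j$, fixed once and for all. Subgroups of finitely generated abelian groups are undistorted. So there are integers $0\le b_j^\pm\le Cv$ with
$$[P_0]+\sum_jb_j^+[A_j]=\sum_jb_j^-[A_j].$$

Given $P\in\mathcal P$, choose covers $A_j^\pm$ of $A_j$ of degrees $db_j^\pm$, not necessarily connected. Put
$$P^+=P\sqcup\bigsqcup_jA_j^+,\qquad P^-=\bigsqcup_jA_j^-.$$
These are patterns with $[P^+]=[P^-]$. Choose letter-preserving permutations $\kappa^\pm$ that are even on the vertices of each letter, and form the two ladders.

The number of boundary circles of an oriented surface has the parity of its Euler characteristic. Hence $\sigma^+$ and $\sigma^-$ have the same sign, and so do $\rho^+$ and $\rho^-$. For each of the surfaces $T=T_e,T_\omega$, the two ladders therefore give covers of the two circles of $\partial T$ with equal degrees and equal signs. Extend them to a connected cover of $T$, as counted below, and glue it in. Omit $T$ if the degree is zero.

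The result is a closed labelled surface $S'$. It is oriented after reversing the orientation of $\hat P^-$. It is connected, because every ladder component meets the cover of $T_\omega$. Its complexity is $N=d(k-\chi(P_0))$, where $k$ depends only on $P_0$ and the $b_j^\pm$, and $|k|\le Cv$.

**Injectivity.** The universal cover of $S'$ is a tree of ladder pieces and $T$-pieces. Apply (L) and (T) alternately along this tree. For each boundary line $\ell$ of a ladder piece, $U_\ell$ contains the discs $h_x\Delta$ of all vertices beyond $\ell$, and misses those of all other vertices.

Hence all the discs $h_x\Delta$ are pairwise disjoint. The group $\pi_1S'$ permutes them freely. So it injects into $\Gamma$, and its image $H'$ has nonempty domain of discontinuity. By (F3), $H'$ is quasi-Fuchsian. It contains a conjugate of a nontrivial power of $\omega$.

**The number of choices.** There are boundedly many stages of choice, each involving a degree $D\le Cdv$.

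- Degree-$D$ covers of $A_j$ have weight $(D!)^{-\chi(A_j)}$.
- A letter occurring $D$ times gives at least $D!/2$ even permutations, and contributes $D$ bands.
- Suppose $T$ has genus $h$, so that $\chi(T)=-2h$. Identify the two boundary fibres in any of $D!$ ways. Choose the monodromy of the first $h-2$ handles freely, except that one generator must be a $D$-cycle. Solve for the last two handles by (F6). This gives at least $(D!)^{-\chi(T)}/(CD)$ connected extensions.

In each case the exponent of $D!$, multiplied by $D$, is the complexity added at that stage. Also $D!$ and $(dv)^D$ agree up to a factor $C^{dv}$. So the constructions, together with all their choices, have weight at least
$$\operatorname{weight}(\mathcal P)\,(dv)^{dk}C^{-dv}.\tag{8.1}$$

**Recovering the construction from $H'$.** For each vertex $x$ of the universal cover of $S'$, record $h_x$, its letter, and its *origin*. The origin says whether $x$ comes from $P$ or from some $A_j^\pm$, and in the latter case which vertex of $A_j$ it covers. There are at most $C$ possible letters and origins.

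These records determine the construction. A vertex is determined by $h_x$, since the discs $h_x\Delta$ are disjoint. Following the known labels therefore recovers the boundary edges, the bands, and the covers of the $A_j$ and of the surfaces $T$.

Two vertices $x,y$ lie in the same ladder piece exactly when no strip contains just one of $h_x\Delta$ and $h_y\Delta$. Within a ladder piece, they lie in the same copy of some $\tilde P^\pm$ exactly when no disc $h_zO_+$ of that piece contains just one of them. This recovers the groupoid $\pi_1(P,V)$ with its labels and boundary edges. It therefore recovers $P$, since a homotopy equivalence of surfaces that is a homeomorphism on the boundary is homotopic, relative to the boundary, to a homeomorphism.

The convex hull of $\Lambda(H')$ contains the axis of $h_x\omega h_x^{-1}$ and misses the open half-space over $h_x\Delta$. Thus $h_x(0)$ is within distance $C$ of the boundary of the hull. By (F3), the coset $H'h_x$ belongs to a set of at most $CN$ cosets determined by $H'$.

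The records amount to choosing at most $Cdv$ of these cosets, with a letter and an origin for each. So one conjugacy class arises from at most $(2+N/(dv))^{Cdv}$ constructions. Dividing (8.1) by this number proves the proposition. ∎

## 9. Proof of the theorem

Since $s_2(M,g)=\sum_{n\le2g-2}a_n$, the definition of $\lambda$ gives
$$\limsup_{g\to\infty}\frac1g\,s_2(M,g)^{1/2g}\le2e^\lambda.\tag{9.1}$$

**Choice of $\omega$.** Suppose a surface subgroup of complexity $N$ is properly contained in one of complexity $j$. Then $j\le N/2$ and the index is $N/j$. By (1.1) and (F6), the number of conjugacy classes arising in this way for a given $j$ is at most
$$(Cj)^j\,N\,2^N(N/j)^N\le N^NC^Nj^{-N/2}.$$
Choose $j_0$, depending only on $M$, so that the sum over $j>j_0$ is at most $N^Ne^{(\lambda-1)N}$.

There are finitely many conjugacy classes of quasi-Fuchsian surface subgroups of complexity at most $j_0$. The convex hulls of their limit sets form a locally finite family. So the geodesics with both endpoints in one such limit set form a closed nowhere dense set. Axes of elements of $\Gamma$ are dense, and we choose $\omega$ with axis outside this set.

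Consequently, at most $N^Ne^{(\lambda-1)N}$ of the classes counted in Proposition 8.1 fail to be maximal.

**The lower bound.** Fix a small $\delta$, and take the families of Proposition 7.1. Apply Proposition 8.1, with $P_0$ a member of the family for $d=1$. Here
$$v\le\delta n,\qquad|k|\le Cv,\qquad N=d(m+k),\qquad|N-dn|\le C\delta dn.$$
Put $\delta'=\delta\log(1/\delta)$. Then
$$(dv)^{dk}\Big(2+\frac N{dv}\Big)^{-Cdv}\ge(dn)^{dk}e^{-C\delta'dn}.$$
The number of conjugacy classes produced is therefore at least
$$(dn)^{dm+dk}e^{(\lambda-C\delta')dn}\ge N^Ne^{(\lambda-C'\delta')N},$$
where $C'$ depends only on $M$. For small $\delta$ and large $d$, at least half of them are maximal.

This holds for every large multiple $N$ of the fixed integer $m+k$. Given $g$, take the largest such $N\le2g-2$. Then $2g-N$ is bounded as $g\to\infty$, and so
$$\liminf_{g\to\infty}\frac1g\,s_0(M,g)^{1/2g}\ge2e^{\lambda-C'\delta'}.$$
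Let $\delta\to0$. Together with (9.1), this proves the theorem with $c(M)=2e^\lambda$. ∎
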